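\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
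\numberwithin{equation}{section}

\begin{document}

\title[Regularity of $\hh$-regular boundaries]{Regularity of $\hh$-regular
boundaries with prescribed sub-Finsler mean curvature in the Heisenberg
group $\hh^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\rr^2$ be a convex body of class $C^2_+$ and $f$ a continuous
function. We study sets in $\hh^1$ with $\hh$-regular boundary that locally
minimize $|\ptl E|_K-\int_Ef$, or are critical in a weak sense. With no
Euclidean regularity assumption, we show that all characteristic curves of the
boundary are $C^2$ and satisfy $H_K=f$. The boundary is locally the intrinsic
graph of a $2/3$-H\"older function, and this exponent is sharp. For local
minimizers and Lipschitz $f$ the function is Euclidean Lipschitz. Consequently,
area-minimizing $C^1_\hh$ graphs are ruled by horizontal segments, and the
entire ones are vertical planes.
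\end{abstract}

\subjclass[2020]{53C17, 49Q10}
\keywords{Prescribed mean curvature; Heisenberg group; sub-Finsler perimeter;
$\hh$-regular surfaces; characteristic curves; Bernstein problem}

\maketitle

\section{Introduction}

The purpose of this paper is to remove the Euclidean Lipschitz hypothesis from
the regularity theorem of Giovannardi and Ritor\'e \cite{GR1} for boundaries
with prescribed mean curvature in the first Heisenberg group $\hh^1$.
Throughout, $K\subset\rr^2$ is a convex body with $0\in\intt(K)$ and of class
$C^2_+$, that is, $\ptl K$ is a $C^2$ curve of positive curvature. It determines
a left-invariant perimeter $|\ptl E|_K$, see \cite{PR}, which is the
sub-Riemannian one when $K$ is the unit disk. Given a continuous function $f$ on
an open set $\Om\subset\hh^1$, we consider
\[
\FF(E,B)=|\ptl E|_K(B)-\int_{E\cap B}f,\qquad B\Subset\Om .
\]

Theorem~3.1 in \cite{GR1} states that the characteristic curves in the boundary
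$S$ of a critical set are of class $C^2$, provided $S$ is both $\hh$-regular and
Euclidean Lipschitz. The first condition is the intrinsic version of $C^1$
regularity \cite{FSS}. The second is a severe additional restriction, since an
$\hh$-regular surface can have Euclidean Hausdorff dimension $5/2$ \cite{KS}.
Without it, smooth deformations may have infinite perimeter, so that there is no
first variation formula to start from, and several characteristic curves may
pass through the same point.

We call $E$ \emph{weakly critical} if, for each $\eps>0$, it minimizes $\FF$
near each boundary point up to the error $\eps|E\triangle E'|$, where $E'$ is
the competing set; see Definition~\ref{def:crit}. Local minimizers are weakly
critical. By Proposition~\ref{prop:lip}, so are all the sets to which
\cite[Theorem~3.1]{GR1} applies.

Our main result is Theorem~\ref{th:main}. It asserts that, if $E$ is weakly
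critical and $S$ is $\hh$-regular, then every characteristic curve of $S$ is of
class $C^2$ and satisfies
\begin{equation}\label{eq:*}\tag{*}
H_K:=\escpr{\nabla_Z\pi_K(\nu_h),Z}=f .
\end{equation}
Here $\nu_h$ is the outer horizontal unit normal, $Z$ the unit characteristic
field, $\pi_K$ the inverse of the Gauss map of $\ptl K$, and $\nabla$ the
Levi-Civita connection. Euclidean regularity now appears among the conclusions.
The surface is locally the intrinsic graph of a function of class $C^{0,2/3}$,
and this function is Euclidean Lipschitz when $E$ is a local minimizer and $f$
is Lipschitz. These conclusions are optimal by Remark~\ref{rk:sharp}, which also
exhibits minimizers with continuous $f$ whose boundary is $\hh$-regular but not
Euclidean Lipschitz.

The $C^2$ regularity of characteristic curves was first proved by Cheng, Hwang
and Yang \cite{CHY} for $C^1$ graphs. Galli and Ritor\'e \cite{GaR} treated
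$C^1$ surfaces in contact three-manifolds, and Galli \cite{Ga} the Euclidean
Lipschitz $\hh$-regular ones. Lipschitz vanishing viscosity minimal graphs were
studied in \cite{CCM}. For $f=0$, stationary intrinsic graphs of Euclidean
Lipschitz functions are ruled by horizontal segments, and the entire stable ones
are vertical planes. This is due to Nicolussi Golo and Serra Cassano \cite{NS}
and, for the $K$-perimeter, to Giovannardi and Ritor\'e \cite{GR2}. Nicolussi
Golo, Serra Cassano and Vedovato \cite{NSV} extended the sub-Riemannian
Bernstein theorem to functions in $W^{1,q}_{loc}$, $q>4$, with exponentially
integrable vertical derivative. All these works assume a control on Euclidean
derivatives. Young \cite{Y2} assumed instead that the surface is ruled, and
proved that an entire area-minimizing ruled intrinsic graph is a vertical plane.
Whether area-minimizing $C^1_\hh$ graphs are ruled is asked in the introduction
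of \cite{NSV}, and the Bernstein problem for $C^1_\hh$ graphs is stated as open
in \cite{Y2}. Corollary~\ref{cor:bern} answers both questions, for every $K$ of
class $C^2_+$. We do not address the regularity of arbitrary minimizers of
finite perimeter, which need not be $\hh$-regular \cite{Pa}.

The proof has two parts. First, $S$ solves \eqref{eq:*} in the viscosity sense.
We deduce that each point lies on a characteristic curve with $H_K\ge f$ and on
another with $H_K\le f$, and an intermediate value argument produces one with
$H_K=f$. Second, we show that two such curves cannot form a narrow neck, since
the area could then be lowered by reconnecting the curves that lie between them.
This yields the Euclidean estimates, which in turn force \eqref{eq:*} on all
characteristic curves.

Section~\ref{sc:prel} contains the background and the definition of weakly
critical sets. In Section~\ref{sc:main} we derive the main theorem from two
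propositions, proved in Sections~\ref{sc:leaves} and~\ref{sc:necks}.
Section~\ref{sc:model} treats the limit problem obtained by blowing up a neck.

\section{Preliminaries}\label{sc:prel}

\subsection{The Heisenberg group}
We replace the third coordinate $t$ of \cite{GR1} by $t+xy$. Then $\hh^1$ is
$\rr^3$, its left translations are the maps
\[
\tau_{a,b,c}(x,y,t)=(x+a,\ y+b,\ t+2bx+c),
\]
and the left-invariant fields $X=\ptl_x+2y\,\ptl_t$, $Y=\ptl_y$, $T=\ptl_t$ are
declared orthonormal. The volume is Lebesgue measure. We identify a horizontal
field $V=V_1X+V_2Y$ with $(V_1,V_2)$. Its divergence is $XV_1+YV_2$.

\subsection{Sub-Finsler perimeter}
Let $\|v\|_*=\max_{k\in K}\escpr{k,v}$. Away from the origin this function is
$C^2$, and its gradient $\pi_K(v)$ is the point of $K$ where the maximum is
attained. We set
\[
L(w)=\|(w,-1)\|_*,\qquad F=L'.
\]
Then $F$ is $C^1$ and $F'>0$, see \cite[Lemma~3.2]{GR1}. Since
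$\pi_K(w,-1)=(F,wF-L)$,
\begin{equation}\label{eq:dpi}
\frac{d}{dw}\,\pi_K(w,-1)=F'(w)\,(1,w).
\end{equation}

For an open set $B$, the perimeter $|\ptl E|_K(B)$ is the supremum of
$\int_E\divv V$ over horizontal fields $V\in C^1_c(B)$ with values in $K$. It
equals $\int_B\|\nu_E\|_*\,d|\ptl E|$, where $|\ptl E|$ is the sub-Riemannian
perimeter measure and $\nu_E$ the outer horizontal unit normal \cite{PR}. We
shall use the standard inequality
\begin{equation}\label{eq:submod}
|\ptl(E\cup G)|_K(B)+|\ptl(E\cap G)|_K(B)\le|\ptl E|_K(B)+|\ptl G|_K(B)
\end{equation}
and the usual calibration argument, in the following form.

\begin{lemma}\label{lm:cal}
Let $G,G'$ have finite perimeter in $B$, with $G\triangle G'\Subset B$. Let $V$
be a continuous horizontal field on $B$ with values in $K$ and continuous
distributional divergence. If $V=\pi_K(\nu_G)$ holds $|\ptl G|$-a.e., then
\[
|\ptl G|_K(B)-|\ptl G'|_K(B)\le\int_B(1_G-1_{G'})\divv V .
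\]
\end{lemma}

\begin{proof}
The right side equals
$\int_B\escpr{V,\nu_G}\,d|\ptl G|-\int_B\escpr{V,\nu_{G'}}\,d|\ptl G'|$. This is
clear for smooth $V$. It follows in general by averaging left translates of $V$
against a mollifier, an operation that commutes with $X$ and $Y$. Now use
$\escpr{V,\nu_G}=\|\nu_G\|_*$ and $\escpr{V,\nu_{G'}}\le\|\nu_{G'}\|_*$.
\end{proof}

\subsection{$\hh$-regular boundaries and intrinsic graphs}
A set $E$ has \emph{$\hh$-regular boundary} $S=\ptl E\cap\Om$ if, near each
point of $S$, we have $E=\{\rho<0\}$ for a continuous function $\rho$ whose
distributional horizontal gradient $\nabla_\hh\rho=(X\rho,Y\rho)$ is continuous
and does not vanish. Then $\nu_E$ is represented by the continuous field
$\nu_h=\nabla_\hh\rho/|\nabla_\hh\rho|$. The field $Z$ is the rotation of
$\nu_h$ by the angle $\pi/2$. A \emph{characteristic curve} is a $C^1$ curve in
$S$ with velocity $Z$.

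Let $u$ be continuous on an open set $D\subset\rr^2$. In our coordinates its
intrinsic graph is $\Gr(u)=\{y=u(x,t)\}$. A \emph{characteristic} of $u$ is a
solution of
\[
\chi'(x)=2u(x,\chi(x)),
\]
which we identify with its graph in $D$. The maximum and the minimum of two
characteristics are characteristics. The next statement collects results of
Ambrosio, Serra Cassano and Vittone \cite{ASV}, Bigolin and Serra Cassano
\cite{BS1,BS2}, and Dafermos \cite{Da}; see also \cite{ADD}.

\begin{theorem}\label{th:graphs}
For continuous $u,w:D\to\rr$ the following are equivalent.
\begin{enumerate}
\item[(a)] The set $\{y>u\}$ has $\hh$-regular boundary in the cylinder over
$D$, with $\nu_h=(w,-1)/\sqrt{1+w^2}$.
\item[(b)] $u_x+(u^2)_t=w$ in the sense of distributions.
\item[(c)] Through each $(x_0,t_0)\in D$ passes a characteristic along which
$du/dx=w$, defined for $|x-x_0|\le\delta$, with $\delta>0$ locally uniform.
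\end{enumerate}
If they hold, then $du/dx=w$ along every characteristic, the $K$-perimeter of
$\{y>u\}$ over an open set $A\subset D$ is $\int_AL(w)\,dx\,dt$, and at each
point of $D$
\begin{equation}\label{eq:little}
u(x,t+s)-u(x,t)=o(|s|^{1/2})\quad\text{as }s\to0.
\end{equation}
\end{theorem}

In this situation $Z=(X+wY)/\sqrt{1+w^2}$, so the characteristic curves are, up
to parameterization, the lifts to $\Gr(u)$ of the characteristics. Each
characteristic is $C^2$, with $\chi''=2w(x,\chi)$. Hence \emph{two
characteristics agree to second order wherever they meet}.

\subsection{Sets with prescribed mean curvature}

\begin{definition}\label{def:crit}
Let $f\in C^0(\Om)$. A set $E$ of locally finite perimeter in $\Om$ is
\emph{weakly critical} for $\FF$ if, for every $p\in\ptl E\cap\Om$ and $\eps>0$,
there is an open neighborhood $B\Subset\Om$ of $p$ such that
\begin{equation}\label{eq:crit}
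\FF(E,B)\le\FF(E',B)+\eps\,|E\triangle E'|
\quad\text{whenever }E\triangle E'\Subset B .
\end{equation}
It is a \emph{local minimizer} if the same is true with $\eps=0$.
\end{definition}

Inequality \eqref{eq:crit} passes to smaller neighborhoods. The next result
shows that the definition covers the setting of \cite{GR1}.

\begin{proposition}\label{prop:lip}
Let $E$ have Euclidean Lipschitz and $\hh$-regular boundary $S$ in $\Om$. Assume
that the first variation of $\FF$ at $E$ vanishes for every smooth vector field
with compact support in $\Om$. Then $E$ is weakly critical.
\end{proposition}

\begin{proof}
Near $p\in S$, the set $E$ is a Lipschitz epigraph in some direction. Take a
right-invariant field having that direction at $p$, and smooth local coordinates
$(z,b)\in\rr^2\times\rr$ in which it equals $\ptl_b$. In a small box around $p$
we have $E=\{b>k(z)\}$ with $k$ Lipschitz. The flow of $\ptl_b$ consists of left
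translations. So the coefficients of $X$ and $Y$ do not depend on $b$, and the
volume element is $m(z)\,dz\,db$. The perimeter of $E$ in the box is
$\int\|N\|_*\,m\,dz$, where $N(z)=\nabla_\hh(k-b)$, and $\nu_h=N/|N|$ a.e.\ on
$\{N\ne0\}$.

Extend $\pi_K(\nu_h)$ and $f|_S$ to a continuous field $V$ and a continuous
function $\tilde f$ independent of $b$. For $\psi=\psi(z)$ smooth with compact
support, the right derivative of $\FF$ along the variation $k+s\psi$ is
\[
0=\int_{\{N\ne0\}}\escpr{V,\nabla_\hh\psi}\,m\,dz
+\int_{\{N=0\}}\|\nabla_\hh\psi\|_*\,m\,dz+\int\tilde f\psi\,m\,dz .
\]
Thus $\int(\escpr{V,\nabla_\hh\psi}+\tilde f\psi)\,m\,dz\le0$, and replacing
$\psi$ by $-\psi$ gives equality. Choosing $\psi=\int\varphi(\cdot,b)\,db$ for a
test function $\varphi$ in the box, we find $\divv V=\tilde f$. By
Lemma~\ref{lm:cal}, $E$ minimizes $|\ptl E|_K-\int_E\tilde f$ in the box. Since
$|f-\tilde f|\le\eps$ near $p$, we obtain \eqref{eq:crit}.
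\end{proof}

\section{Characteristic curves are $C^2$}\label{sc:main}

In this section we prove the main result, assuming
Propositions~\ref{prop:leaves} and~\ref{prop:est} below.

\begin{theorem}\label{th:main}
Let $K\subset\rr^2$ be a convex body of class $C^2_+$ with $0\in\intt(K)$, let
$\Om\subset\hh^1$ be open, and let $f\in C^0(\Om)$. Let $E$ be weakly critical
for $\FF$, with $\hh$-regular boundary $S$ in $\Om$. Then:
\begin{enumerate}
\item[(i)] Every characteristic curve of $S$ is of class $C^2$, and $H_K=f$
along it.
\item[(ii)] $S$ is locally the intrinsic graph of a function $u\in C^{0,2/3}$
whose intrinsic gradient $w=u_x+(u^2)_t$ belongs to $C^{0,1/3}$, both with
respect to the Euclidean distance.
\item[(iii)] If $E$ is a local minimizer and $f$ is locally Euclidean Lipschitz,
then $u$ and $w$ are locally Euclidean Lipschitz.
\end{enumerate}
\end{theorem}

We fix some notation, to be kept until the end of Section~\ref{sc:necks}. Let
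$p\in S$. After a left translation and a rotation about the vertical axis, which
replaces $K$ by a rotated body, we may assume $p=0$ and $\nu_h(p)=-Y$. By the
implicit function theorem \cite[Theorem~6.5]{FSS}, in a box around $p$ we have
$E=\{y>u(x,t)\}$, where $u,w:D\to\rr$ are bounded and satisfy the conditions of
Theorem~\ref{th:graphs}. Put
\[
g(x,t)=\frac{f(x,u(x,t),t)}{F'(w(x,t))},\qquad \Lambda=1+2\sup|u| .
\]
Let $I=[-r,r]$ and $D_j=I\times[-3j\Lambda r,3j\Lambda r]$ for $j=1,2,3$, with
$r>0$ so small that $D_3\subset D$. Let
$D_0=[-r/2,r/2]\times[-\Lambda r,\Lambda r]$. A graph over $I$ with slope
bounded by $\Lambda$ that meets $D_j$, $j\le2$, is contained in $D_{j+1}$.

A \emph{leaf} is a characteristic $\chi:I\to\rr$ such that
\begin{equation}\label{eq:leaf}
\frac{d}{dx}\,w(x,\chi(x))=g(x,\chi(x))\quad\text{for all }x\in I.
\end{equation}
Equivalently, $\frac{d}{dx}F(w)=f$ along the lift of $\chi$.

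\begin{proposition}\label{prop:leaves}
Every point of $D_2$ lies on a leaf.
\end{proposition}

\begin{proposition}\label{prop:est}
As $s\to0$ we have, uniformly for $(x,t)\in D_0$,
\[
u(x,t+s)-u(x,t)=o(|s|^{2/3}),\qquad w(x,t+s)-w(x,t)=o(|s|^{1/3}).
\]
Under the hypotheses of \textup{(iii)}, both differences are $O(|s|)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\chi$ be any characteristic through $(x_0,t_0)\in\intt D_0$. Take a leaf
$\bar\chi$ through the same point and put $e=\chi-\bar\chi$. Given $\eps>0$,
Proposition~\ref{prop:est} yields $|e'|\le3\eps|e|^{2/3}$ near $x_0$. There
$(|e|+\delta)^{1/3}$ is $\eps$-Lipschitz for every $\delta>0$, and so
$|e(x)|\le\eps^3|x-x_0|^3$. The estimate for $w$ now gives
\[
w(x,\chi(x))-w(x,\bar\chi(x))=o(|x-x_0|).
\]
Hence $w(x,\chi(x))$ has derivative $g(x_0,t_0)$ at $x_0$. As the point was
arbitrary and $g$ is continuous, $\chi$ is $C^3$ in $\intt D_0$. Its lift
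$(x,\chi'/2,\chi)$ is $C^2$, and remains so when parameterized by arc length. By
\eqref{eq:dpi} and the expression of $Z$,
\[
H_K=\frac{1}{1+w^2}\,\Big\langle F'(w)\frac{dw}{dx}\,(1,w),(1,w)\Big\rangle
=F'(w)\,g=f .
\]
This proves (i). The leaves are uniformly Lipschitz, and so are $u$ and $w$
along them. Two points close to the origin can be joined by an arc of a leaf and
a segment parallel to the $t$-axis, with total length comparable to their
distance. So (ii) and (iii) follow from Proposition~\ref{prop:est}.
\end{proof}

\begin{corollary}\label{cor:bern}
Let $E$ have $\hh$-regular boundary $S$ in $\Om$.
\begin{enumerate}
\item If $E$ is a local minimizer of the $K$-perimeter, then $S$ is locally the
intrinsic graph of a Euclidean Lipschitz function and is foliated by horizontal
straight segments.
\item If $\Om=\hh^1$ and $E$ minimizes the $K$-perimeter under all compactly
supported perturbations, then each component of $S$ is a vertical plane. In
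particular, an entire area-minimizing $C^1_\hh$ intrinsic graph is a vertical
plane.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} with $f=0$. Since $u$ is Lipschitz, exactly one
characteristic passes through each point, and $w$ is constant along it. This
gives (1). By the main theorem of \cite{GR2}, a complete, oriented, connected
and stable surface that is locally the intrinsic graph of a Euclidean Lipschitz
function is a vertical plane. In (2), each component of $S$ has this regularity
by (1). It is complete because it is closed, and stable because $E$ is
minimizing.
\end{proof}

\begin{remark}\label{rk:sharp}
The three conclusions of Theorem~\ref{th:main} are optimal. For (i) this follows
from the Pansu-Wulff shapes, see \cite[Remark~3.5]{GR1}, and
Proposition~\ref{prop:lip}.

For (ii), take $2/3<\alpha<1$ and $u=|t|^\alpha$, so that
$w=2\alpha t|t|^{2\alpha-2}$ is continuous. The continuous function
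\[
A(y,t)=2\alpha\,t\,\Big(\frac{t^2+|y|^{2/\alpha}}{2}\Big)^{\alpha-1}
\]
equals $w$ on $\Gr(u)$ and is $C^1$ off the $x$-axis. There the field
$V=\pi_K(A,-1)$ has divergence $f=F'(A)(2yA_t+AA_y)$. The last factor is
homogeneous of degree $3\alpha-2>0$ under $(y,t)\mapsto(\la^\alpha y,\la t)$, so
$f$ extends continuously by zero. As $V$ is bounded, $\divv V=f$ in the sense of
distributions on $\hh^1$. By Lemma~\ref{lm:cal}, $E=\{y>|t|^\alpha\}$ minimizes
$\FF$. Its boundary is $\hh$-regular and has a cuspidal edge. Thus $2/3$ cannot
be increased, and (iii) fails for merely continuous $f$.

For (iii), the function $u=\max\{t,0\}/(2x)$ on $\{x>0\}$ is not $C^1$ and has
$w=0$. Its epigraph is calibrated by the constant field $\pi_K(0,-1)$. Examples
of this type go back to \cite{Pa}.
\end{remark}

\begin{remark}
Even when $u$ is a Sobolev function, the distributional Euler-Lagrange equation
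does not imply (i). Let $u=\frac32(x^2-|t-x^3|^{2/3})$. The parabolas
$t=x^3-(x-a)^3$, $a\in\rr$, are characteristics that foliate the plane, and
$w=3a$ on them. Passing to the variables $(x,a)$ shows that
$\int(v_x+2(uv)_t)F(w)\,dx\,dt=0$ for all test functions $v$. However, $t=x^3$
is also a characteristic, and $w=3x$ along it. For non-uniqueness of horizontal
curves see also \cite[Remark~3.7]{NG}.
\end{remark}

\section{Existence of leaves}\label{sc:leaves}

Proposition~\ref{prop:leaves} rests on the following one-sided statement, whose
proof is given at the end of the section.

\begin{lemma}\label{lm:oneside}
Let $q=(x_0,t_0)$ and let $J\ni x_0$ be a compact interval such that the cone
$\{x\in J,\ |t-t_0|\le\Lambda|x-x_0|\}$ lies in $D$. There are characteristics
$\chi^+,\chi^-:J\to\rr$ through $q$ for which the functions
\[
x\mapsto\pm\Big(w(x,\chi^\pm(x))-\int_{x_0}^xg(s,\chi^\pm(s))\,ds\Big)
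\]
are non-decreasing.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:leaves}]
Let $q=(x_0,t_0)\in D_2$. We construct the leaf on $[x_0,r]$; the construction
on $[-r,x_0]$ is analogous. All the curves below stay in $D_3$. Let
$\delta=(r-x_0)/n$ and $x_1=x_0+\delta$, and let $\omega$ be the largest
oscillation of $g$ between points of $D_3$ at distance at most
$(1+\Lambda)\delta$. Put
\[
\Theta(t)=w(x_1,t)-w(q)-\delta g(q).
\]
The curves given by Lemma~\ref{lm:oneside} on $[x_0,x_1]$ satisfy
$\Theta(\chi^+(x_1))\ge-\delta\omega$ and $\Theta(\chi^-(x_1))\le\delta\omega$.
Since $\Theta$ is continuous, there is $t_1$ between $\chi^-(x_1)$ and
$\chi^+(x_1)$ with $|\Theta(t_1)|\le\delta\omega$. Follow a characteristic
backwards from $(x_1,t_1)$ until it meets $\chi^+$ or $\chi^-$, and continue
along that curve. This gives a characteristic joining $q$ to $(x_1,t_1)$.

Repeat the construction from $(x_1,t_1)$. After $n$ steps we have a
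characteristic $\chi_n$ on $[x_0,r]$ through $q$ such that
\[
\Big|w(x,\chi_n(x))-w(q)-\int_{x_0}^xg(s,\chi_n(s))\,ds\Big|\le4r\omega
\]
at all the points $x=x_0+j\delta$. As $n\to\infty$ we have $\omega\to0$, and a
subsequence of $\chi_n$ converges uniformly to a characteristic satisfying
\eqref{eq:leaf}.
\end{proof}

For a $C^2$ function $\varphi(x,t)$ we write
$\XX_\varphi=\ptl_x+2\varphi\,\ptl_t$. Then $\XX_\varphi^2\varphi$ is the second
derivative of $\varphi$ along its own characteristics, so it is unchanged when
$\Gr(\varphi)$ is moved by a left translation. The next lemma adapts the
classical fact that perimeter minimizers are viscosity solutions, see \cite{CC}.

\begin{lemma}\label{lm:visc}
Let $\varphi$ be $C^2$ near $q\in D$, with $\varphi(q)=u(q)$. If $\varphi\ge u$
near $q$, then $\XX_\varphi^2\varphi(q)\ge g(q)$. If $\varphi\le u$ near $q$,
then $\XX_\varphi^2\varphi(q)\le g(q)$.
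\end{lemma}

\begin{proof}
Adding $\pm|\cdot-q|^4$, we may assume that the contact is strict.
Differentiating $u-\varphi$ along a characteristic of $u$ gives
$\XX_\varphi\varphi(q)=w(q)$. Let $p\in S$ be the point over $q$. The $C^1$
field $V=\pi_K(\XX_\varphi\varphi,-1)$ does not depend on $y$, and
\[
\divv V(p)=F'(w(q))\,\XX_\varphi^2\varphi(q).
\]
Suppose $\varphi\ge u$ and $\XX_\varphi^2\varphi(q)<g(q)$. Let $V_\delta$ be
defined as $V$, with $\varphi-\delta$ in place of $\varphi$. Then
$V_\delta\to V$ in $C^1$ as $\delta\to0$. We can therefore choose $\eps>0$ and a
small neighborhood $B$ of $p$ such that \eqref{eq:crit} holds and
$\divv V_\delta\le f-2\eps$ in $B$ for all small $\delta>0$. Let
$G=\{y>\varphi-\delta\}\cap B$. For small $\delta$, the set $G\setminus E$ has
positive measure and is compactly contained in $B$. By \eqref{eq:submod} and
Lemma~\ref{lm:cal}, applied with $V_\delta$,
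\[
|\ptl(E\cup G)|_K(B)-|\ptl E|_K(B)\le|\ptl G|_K(B)-|\ptl(E\cap G)|_K(B)
\le\int_{G\setminus E}(f-2\eps).
\]
This contradicts \eqref{eq:crit} for $E'=E\cup G$.

If $\varphi\le u$ and $\XX_\varphi^2\varphi(q)>g(q)$, we use $\varphi+\delta$
and $G=\{y>\varphi+\delta\}\cap B$. In the same way,
\[
|\ptl(E\cap G)|_K(B)-|\ptl E|_K(B)\le|\ptl G|_K(B)-|\ptl(E\cup G)|_K(B)
\le-\int_{(E\cap B)\setminus G}(f+2\eps),
\]
again contradicting \eqref{eq:crit}.
\end{proof}

We now regularize $u$ by taking an envelope of left translates of its graph.
This is a variant of the sup-convolution of \cite{JLS}, which was used in Carnot
groups by Wang \cite{Wa}. The point is that, thanks to \eqref{eq:little}, the
envelope is never tangent to $Y$.

\begin{proof}[Proof of Lemma~\ref{lm:oneside}]
We construct $\chi^+$ using only Theorem~\ref{th:graphs} and the first
inequality in Lemma~\ref{lm:visc}. The same argument applied to $-u(x,-t)$,
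$-w(x,-t)$ and $-g(x,-t)$ gives $\chi^-$. Fix an open set $D'\Subset D$
containing the cone. For small $\delta>0$ define on $\overline{D'}$
\[
u_\delta(x,t)=\max_{a^2+b^2+c^2\le\delta^2}
\big\{u(x-a,\ t-2b(x-a)-c)+b\big\}.
\]
This is the upper envelope of the surfaces $\tau_{a,b,c}(\Gr(u))$. It is
continuous, and $u_\delta\to u$ uniformly as $\delta\to0$.

\emph{Step 1: $u_\delta$ is locally semiconvex.} Given $p=(x,y,t)$ and
$p'=(x',y',t')$, let $N(p,p')=a^2+b^2+c^2$, where $\tau_{a,b,c}(p')=p$.
Explicitly,
\[
a=x-x',\qquad b=y-y',\qquad c=t-t'-2bx'.
\]
If $p\in\Gr(u_\delta)$, then $N(p,\cdot)\ge\delta^2$ on $\Gr(u)$, since
otherwise a point above $p$ would lie on one of the translates. Equality holds
at some $p'\in\Gr(u)$, and we then call $(p,p')$ a contact pair.

We claim that $\ptl_yN=-\ptl_{y'}N=2b-4cx'$ does not vanish at a contact pair.
If it did, Taylor's formula and \eqref{eq:little} would give
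\[
0\le N\big(p,(x',u(x',t'+s),t'+s)\big)-\delta^2=-2cs+o(|s|).
\]
Hence $c=0$, and then $b=0$. The derivative of $N(p,\cdot)$ at $p'$ along the
lift of a characteristic is then $-2a$, and it vanishes because $p'$ is a
minimum point. So $N(p,p')=0$, a contradiction.

The contact pairs form a compact set, so $|\ptl_yN|$ has a positive lower bound
on it. By the implicit function theorem, near $p$ the ellipsoid
$\{N(\cdot,p')=\delta^2\}$ is the graph of a smooth function of $(x,t)$. The
size of its domain and its $C^2$ norm are controlled independently of the pair.
This function touches $u_\delta$ from below. Hence $u_\delta$ is locally
semiconvex, and in particular locally Lipschitz, in $D'$.

\emph{Step 2: a differential inequality.} Write $v=u_\delta$, $A=(1,2v)$ and
$W=v_x+2vv_t$. The distributional Hessian $D^2v$ is a measure with non-negative
singular part. By Alexandrov's theorem, its density is a.e.\ the Hessian in a
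pointwise second order expansion of $v$, see \cite[Chapter~6]{EG}. Thus
$W\in BV_{loc}$ and
\[
A\cdot DW=D^2v(A,A)+2v_tW\,dx\,dt .
\]
At a point where the expansion holds, the Taylor polynomial plus an arbitrarily
small positive quadratic term touches $v$ from above. It then also touches a
translate $\tau_{a,b,c}(\Gr(u))$ with $a^2+b^2+c^2\le\delta^2$.
Lemma~\ref{lm:visc} and the invariance of $\XX_\varphi^2\varphi$ show that the
density of $A\cdot DW$ is at least $g-\omega_\delta$, for a constant
$\omega_\delta$ that tends to $0$ with $\delta$. Therefore
\begin{equation}\label{eq:ADW}
A\cdot DW\ge(g-\omega_\delta)\,dx\,dt .
\end{equation}

\emph{Step 3: restriction to characteristics.} We use a commutator argument as
in \cite{DL}. Let $\rho_j$ be a mollifier supported in the disk of radius $1/j$,
and let $W_j=W*\rho_j$. By \eqref{eq:ADW},
\[
A\cdot DW_j\ge(g-\omega_\delta)*\rho_j+r_j,\qquad
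r_j(z)=\int\rho_j(z-z')\,(A(z)-A(z'))\cdot dDW(z').
\]
Since $A$ is locally Lipschitz, $r_j=O(1/j)$ in $L^1_{loc}$. The characteristics
of $v$, labelled by their value at $x_0$, define bi-Lipschitz coordinates around
the one through $q$. By Fubini's theorem, after passing to a subsequence, on
almost every one of them we have $r_j\to0$ and $W_j\to W=\chi''/2$ in $L^1(J)$.
For these characteristics
\[
\chi'''\ge2g(x,\chi)-2\omega_\delta\quad\text{in the sense of distributions.}
\]
This inequality is stable under uniform convergence. So it holds for the
characteristic $\chi_\delta$ of $u_\delta$ through $q$. Along a sequence
$\delta\to0$, the curves $\chi_\delta$ converge uniformly to a characteristic
$\chi^+$ of $u$ with $(\chi^+)'''\ge2g(x,\chi^+)$. Since
$(\chi^+)''=2w(x,\chi^+)$, the lemma follows.
\end{proof}

\section{Leaves do not form necks}\label{sc:necks}

Here we prove Proposition~\ref{prop:est}. A \emph{blow-up sequence} consists of
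leaves $\chi_k^-\le\chi_k^+$ contained in $D_2$, points $x_k\in I$, and positive
numbers $\ell_k$, $\mu_k$ such that
\[
(x_k,\chi_k^-(x_k))\to q_\infty\in(\intt I)\times\rr,\qquad\ell_k\to0,\qquad
(\chi_k^+-\chi_k^-)(x_k)=\mu_k\ell_k^2\to0,
\]
and such that one of the following holds:
\begin{enumerate}
\item[(A)] the sequence $\ell_k/\mu_k$ is bounded;
\item[(B)] $E$ is a local minimizer and $f$ is locally Euclidean Lipschitz.
\end{enumerate}
A leaf $\chi$ with $\chi_k^-\le\chi\le\chi_k^+$ is \emph{rescaled} to the
function $\eta$ defined by
\begin{equation}\label{eq:resc}
\chi(x)=\chi_k^-(x)+\mu_k\ell_k^2\,\eta(\xi),\qquad x=x_k+\ell_k\xi .
\end{equation}
Denote by $u^-(x)$, $w^-(x)$, $f^-(x)$ the values of $u$, $w$, $f$ along
$\chi_k^-$ or its lift. Along $\chi$ we have
\begin{equation}\label{eq:uw}
u=u^-+\tfrac12\mu_k\ell_k\,\eta',\qquad w=w^-+\tfrac12\mu_k\,\eta''.
\end{equation}
We write $\eta_k^+$ for the rescaling of $\chi_k^+$. The second order Taylor
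polynomial of $\eta$ at $0$ is denoted by $\mathsf T\eta$, and $|\mathsf T\eta|$
is the norm of its vector of coefficients.

\begin{lemma}\label{lm:taylor}
Given a blow-up sequence and $R>0$, there are $\eps_k\to0$ such that, for large
$k$, all rescaled leaves satisfy
$\|\eta-\mathsf T\eta\|_{C^2[-R,R]}\le\eps_k(1+|\mathsf T\eta|)$.
\end{lemma}

\begin{proof}
For $|\xi|\le R$ the points of the leaves under consideration tend uniformly to
$q_\infty$. Hence $F(w)-F(w^-)=a(\xi)(w-w^-)$, where $a\to F'(w(q_\infty))>0$
uniformly. Subtracting the equations of the two leaves gives
\[
(a\eta'')'=\frac{2\ell_k}{\mu_k}\,(f-f^-).
\]
In case (A) the right side tends uniformly to $0$. In case (B) it is bounded by
$C\ell_k^2(|\eta|+|\eta'|)$, by \eqref{eq:resc} and \eqref{eq:uw}. Gronwall's
inequality bounds $(\eta,\eta',a\eta'')$ by $C(1+|\mathsf T\eta|)$ on $[-R,R]$.
So the oscillation of $a\eta''$, and hence that of $\eta''$, is
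$o(1)(1+|\mathsf T\eta|)$.
\end{proof}

\begin{lemma}\label{lm:neck}
There is no blow-up sequence with $\mathsf T\eta_k^+=1+\xi^2$ for all $k$.
\end{lemma}

We first show how this lemma gives the estimates.

\begin{proof}[Proof of Proposition~\ref{prop:est}]
Suppose that one of the assertions fails along pairs of points
$(x_k,t_k),(x_k,t_k+s_k)\in D_1$, with $|x_k|\le r/2$ and $s_k\downarrow0$. We
may assume that the points converge. Take leaves through them. Replacing these
by their minimum and maximum (see Lemma~\ref{lm:chain} below), we get leaves
$\chi_k^-\le\chi_k^+$. Their difference $h_k$ satisfies $h_k(x_k)=s_k$, while
$h_k'(x_k)$ and $h_k''(x_k)$ are twice the increments of $u$ and $w$. Define
$\ell_k$ and $\mu_k$ by
\[
\max\big\{\ell_k|h_k'(x_k)|,\ \ell_k^2|h_k''(x_k)|\big\}=s_k=\mu_k\ell_k^2 .
\]
If the first assertion fails, then $\ell_k\le Cs_k^{1/3}$, so $\ell_k\to0$ and
(A) holds. If the second fails, then $\ell_k\to0$ and (B) holds. In both cases
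we have a blow-up sequence.

By Lemma~\ref{lm:taylor}, a subsequence of $\eta_k^+$ converges in
$C^2_{loc}(\rr)$ to a non-negative, non-constant polynomial of degree at most
two. Its leading coefficient $\theta$ is therefore positive. So $\eta_k^+$ has a
local minimum at a point $\xi_k$, with $\xi_k$ bounded, $\eta_k^+(\xi_k)\le1$
and $(\eta_k^+)''(\xi_k)\to2\theta$. The minimum value is positive, because
characteristics agree to second order where they meet. Set
\[
\bar x_k=x_k+\ell_k\xi_k,\qquad\bar\mu_k=\tfrac12h_k''(\bar x_k),\qquad
\bar\ell_k^{\,2}=h_k(\bar x_k)/\bar\mu_k .
\]
Then $\bar\mu_k/\mu_k\to\theta$ and $\bar\ell_k\le C\ell_k$. These data form a
new blow-up sequence, for which $\mathsf T\eta_k^+=1+\xi^2$. This contradicts
Lemma~\ref{lm:neck}.
\end{proof}

To prove Lemma~\ref{lm:neck} we fill the region between two leaves by an ordered
family of leaves. The construction is similar to that of Lagrangian
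parameterizations in \cite{BCS}.

\begin{lemma}\label{lm:chain}
The maximum and the minimum of two leaves are leaves. Two leaves
$\chi^-\le\chi^+$ contained in $D_2$ are joined by a non-decreasing path of
leaves, continuous in $C^2(I)$.
\end{lemma}

\begin{proof}
At a common point of two leaves, the two functions $w(x,\chi(x))$ have the same
value and the same derivative. This gives the first claim.

The set of leaves between $\chi^-$ and $\chi^+$ is compact in $C^2(I)$. A
maximal totally ordered subset $\mathcal C$ is closed and contains $\chi^\pm$.
The map $\chi\mapsto\int_I\chi$ is an increasing homeomorphism from $\mathcal C$
onto a compact subset of $\rr$. A gap in this subset would correspond to
consecutive elements $\chi_1\le\chi_2$ of $\mathcal C$. By
Proposition~\ref{prop:leaves} there is a leaf $\chi$ through a point strictly
between them. Then $\max\{\chi_1,\min\{\chi,\chi_2\}\}$ could be added to
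$\mathcal C$, a contradiction. So the image is an interval.
\end{proof}

A \emph{family} on a compact interval $J$ is a continuous map
$\sg\mapsto\eta_\sg$ from $[0,1]$ to $C^2(J)$ such that $\eta_\sg(\xi)$ is
non-decreasing in $\sg$. Its \emph{energy} is
\[
\EE(\eta)=\int_J\Big(\int_0^1\eta_\sg''(\xi)^2\,d_\sg\eta_\sg(\xi)\Big)d\xi,
\]
where the inner integral is a Stieltjes integral in $\sg$. The energy is
continuous under convergence in $C^2(J)$ uniform in $\sg$. It is invariant under
\emph{relabellings}, that is, continuous non-decreasing surjections of $[0,1]$.

A family is \emph{tame} if any two of its curves agree to second order wherever
they meet. In that case $U(\xi,\eta_\sg)=\eta_\sg'$ and
$W(\xi,\eta_\sg)=\eta_\sg''$ define continuous functions on the region swept by
the curves, and $\EE(\eta)=\iint W^2$. Up to normalization, this is the
intrinsic Dirichlet energy studied by Young \cite{Y1}.

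A \emph{competitor} for a family $P$ on $[-R,R]$ is a family $\zeta$ such that
$\zeta_0=P_0$, $\zeta_1=P_1$, and $\zeta_\sg=P_{\alpha_\pm(\sg)}$ in a fixed
neighborhood of $\pm R$, for some relabellings $\alpha_-$ and $\alpha_+$. The
two relabellings may differ. The following result is proved in
Section~\ref{sc:model}.

\begin{proposition}\label{prop:model}
Let $h(\xi)=1+\xi^2$. Let $P_\sg$, $\sg\in[0,1]$, be a continuous path of
polynomials of degree at most two, with $P_0=0$, $P_1=h$, and $P_\sg(\xi)$
non-decreasing in $\sg$ for all $\xi\in\rr$. Then, for some $R>0$, the family
$P$ has a competitor $\zeta$ on $[-R,R]$ with $\EE(\zeta)<\EE(P)$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lm:neck}]
Suppose that such a sequence exists. By \eqref{eq:uw} at $\xi=0$ and the
continuity of $w$, we have $\mu_k\to0$.

\emph{Step 1: the limit.} Join $\chi_k^-$ to $\chi_k^+$ by
Lemma~\ref{lm:chain}, and let $\eta^k_\theta$, $\theta\in[0,1]$, be the rescaled
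leaves. We change to the parameter
\[
\sg=\Big(1-\frac1k\Big)\frac{\int_{-1}^1\eta^k_\theta}{\int_{-1}^1\eta^k_1}
+\frac\theta k .
\]
By Lemma~\ref{lm:taylor}, $\eta_1^k\to h$ in $C^2_{loc}$. Since the curves are
ordered,
\[
\|\eta^k_\sg-\eta^k_{\sg'}\|_{L^1[-1,1]}\le C|\sg-\sg'|.
\]
Lemma~\ref{lm:taylor} and the inequalities $0\le\eta_\sg^k\le\eta_1^k$ show that
the polynomials $\mathsf T\eta^k_\sg$ are uniformly bounded, and then that
$|\mathsf T\eta^k_\sg-\mathsf T\eta^k_{\sg'}|\le C|\sg-\sg'|+o(1)$. By the
Arzel\`a-Ascoli argument, a subsequence satisfies $\eta_\sg^k\to P_\sg$ in
$C^2_{loc}(\rr)$, uniformly in $\sg$, where $P$ is as in
Proposition~\ref{prop:model}. Fix $R$, $\zeta$ and $\alpha_\pm$ given by that
proposition.

\emph{Step 2: the comparison sets.} Take a smooth partition of unity
$\la_-+\la_0+\la_+=1$ on $[-R,R]$. We require that $\la_\pm=1$ near $\pm R$,
that $\la_-$ and $\la_+$ have disjoint supports contained in the neighborhoods
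where $\zeta=P_{\alpha_\pm}$, and that $\{\la_0>0\}$ is an interval. Define
\[
\zeta^k_\sg=\la_-\,\eta^k_{\alpha_-(\sg)}+\la_+\,\eta^k_{\alpha_+(\sg)}
+\la_0\,\eta_1^k\Big(\Big(1-\frac1k\Big)\frac{\zeta_\sg}{h}+\frac\sg k\Big).
\]
For large $k$ this is a competitor for $\eta^k$, and $\zeta^k\to\zeta$ in $C^2$,
uniformly in $\sg$. It is tame. Indeed, it is strictly increasing in $\sg$ where
$\la_0>0$, and elsewhere it agrees to second order with $\eta^k_{\alpha_-}$ or
$\eta^k_{\alpha_+}$.

Let $\Sigma_k=\{|x-x_k|\le R\ell_k,\ \chi_k^-\le t\le\chi_k^+\}$. Define
$\tilde u,\tilde w$ on $\Sigma_k$ by \eqref{eq:resc} and \eqref{eq:uw}, with
$\zeta^k_\sg$ in place of $\eta$, and let them equal $u,w$ elsewhere. They agree
with $u,w$ on $\chi_k^\pm$ and near the two vertical sides of $\Sigma_k$, so
they are continuous. They satisfy condition (c) of Theorem~\ref{th:graphs}. In
$\Sigma_k$ we use the new curves. Below and above $\Sigma_k$ we use
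characteristics of $u$, truncated by $\chi_k^-$ and $\chi_k^+$.

Let $E_k$ be obtained from $E$ by replacing $u$ with $\tilde u$. We have
$|\tilde u-u|\le C\mu_k\ell_k$ and $|\Sigma_k|\le C\mu_k\ell_k^3$. Thus
$E\triangle E_k$ shrinks to the point $p_\infty\in S$ over $q_\infty$, and
\begin{equation}\label{eq:vol}
|E\triangle E_k|\le C\mu_k^2\ell_k^4 .
\end{equation}

\emph{Step 3: comparison.} Expanding $L$ to second order at $w^-(x)$, we see
that the perimeter of $E_k$ minus that of $E$ equals
\[
\iint_{\Sigma_k}F(w^-)(\tilde w-w)\,dx\,dt
+\tfrac18F'(w(q_\infty))\,\mu_k^3\ell_k^3\,\big(\EE(\zeta^k)-\EE(\eta^k)+o(1)\big).
\]
The function $F(w^-)$ depends only on $x$ and has derivative $f^-$. By
Theorem~\ref{th:graphs}(b), the first integral is $-\iint f^-(\tilde u-u)$.
Hence, for any small neighborhood $B$ of $p_\infty$ and large $k$,
\begin{equation}\label{eq:comp}
\begin{split}
\FF(E_k,B)-\FF(E,B)={}&\tfrac18F'(w(q_\infty))\,\mu_k^3\ell_k^3\,
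\big(\EE(\zeta)-\EE(P)+o(1)\big)\\
&+\iint_{\Sigma_k}\int_u^{\tilde u}\big(f(x,y,t)-f^-(x)\big)\,dy\,dx\,dt .
\end{split}
\end{equation}
In case (A), \eqref{eq:vol} gives $|E\triangle E_k|\le C\mu_k^3\ell_k^3$. The
last integral is then $o(\mu_k^3\ell_k^3)$ by the continuity of $f$. As
$\EE(\zeta)<\EE(P)$, identity \eqref{eq:comp} contradicts \eqref{eq:crit} at
$p_\infty$ for small $\eps$. In case (B), the last integrand is
$O(\mu_k\ell_k)$, so the integral is $O(\mu_k^3\ell_k^5)$. Now \eqref{eq:comp}
contradicts \eqref{eq:crit} with $\eps=0$.
\end{proof}

\section{The limit problem}\label{sc:model}

This section is independent of the surface $S$. We write $x$ instead of $\xi$,
and $C$ denotes absolute constants. Write a path as in
Proposition~\ref{prop:model} in the form $a_\sg+b_\sg x+c_\sg x^2$. Its
increments are non-negative polynomials. So $a$ and $c$ are non-decreasing from
$0$ to $1$, $b_0=b_1=0$, and
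\begin{equation}\label{eq:disc}
(b_{\sg'}-b_\sg)^2\le4(a_{\sg'}-a_\sg)(c_{\sg'}-c_\sg)\le4(c_{\sg'}-c_\sg),
\qquad\sg\le\sg'.
\end{equation}
We call such a path $Q$ \emph{strict} if it is smooth and each $\ptl_\sg Q_\sg$
is a positive polynomial of degree exactly two.
Proposition~\ref{prop:model} follows from two estimates that are uniform over
strict paths. We put $b^-=\max\{-b,0\}$.

\begin{lemma}\label{lm:bnonzero}
Let $Q$ be strict and $R\ge8$. Then $Q$ has a competitor $\zeta$ on $[-R,R]$
with
\[
\EE(\zeta)\le\EE(Q)-\frac1{64}\int_0^1(b^-)^3\,dc+\frac CR .
\]
\end{lemma}

\begin{lemma}\label{lm:bzero}
There are absolute constants $e_0,R_0>0$ such that, if $Q$ is strict with
$b\equiv0$ and $R\ge2R_0$, then $Q$ has a competitor $\zeta$ on $[-R,R]$ with
$\EE(\zeta)\le\EE(Q)-e_0+C/R$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $B_jP$ be the $j$-th Bernstein polynomial of $P$ in the variable $\sg$. The
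paths
\[
Q^j_\sg=(1-1/j)(B_jP)_\sg+\sg h/j
\]
are strict and converge uniformly to $P$. They have $b\equiv0$ if $P$ does. If
$b\not\equiv0$ for $P$, we may assume, after the reflection $x\mapsto-x$, that
$b$ takes a negative value. Then $\int(b^-)^3dc>0$ by \eqref{eq:disc}, and this
number is the limit of the corresponding integrals for $Q^j$.

In both cases the lemmas give $R,\theta>0$ and, for all large $j$, competitors
$\zeta^j$ for $Q^j$ on $[-R,R]$ with $\EE(\zeta^j)\le\EE(Q^j)-\theta$. Let
$\alpha^j_\pm$ be their relabellings. Take a smooth function $\psi(x)$ with
values in $[0,1]$, equal to $0$ near $\pm R$ and to $1$ near $\pm(R+1)$. Extend
$\zeta^j_\sg$ to $R\le\pm x\le R+1$ as
$((1-\psi)Q^j+\psi P)_{\alpha^j_\pm(\sg)}$. The result is a competitor for $P$
on $[-R-1,R+1]$. By the continuity of the energy and its invariance under
relabellings, its energy is at most $\EE(P)-\theta+o(1)$ as $j\to\infty$.
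\end{proof}

From now on $Q$ is strict and parameterized so that $c_\sg=\sg$. Its functions
$U,W$ are smooth on $\Sigma=\{|x|\le R,\ 0\le t\le h(x)\}$, and
\[
W(x,Q_s(x))=2s,\qquad W_x+UW_t=0,\qquad W_t>0 .
\]
Let $\zeta$ be a tame competitor with functions $\tilde U,\tilde W$. The
difference $v=\tilde U-U$ is continuous and vanishes on $\ptl\Sigma$.
Theorem~\ref{th:graphs}, applied to $\tilde U/2$ and $\tilde W/2$, gives
$\tilde W-W=v_x+(Uv+v^2/2)_t$ in the interior of $\Sigma$. Multiplying by $2W$
and integrating by parts, we obtain
\begin{equation}\label{eq:id}
\EE(\zeta)-\EE(Q)=\iint_\Sigma\big((\tilde W-W)^2-v^2W_t\big)\,dx\,dt .
\end{equation}
So we look for a competitor with different slopes but nearly the same $W$.

In both proofs below, $\la(x)=\la_1(x/R)$. Here $\la_1:\rr\to[0,1]$ is a fixed
smooth function, equal to $1$ on $[-\frac12,\frac12]$ and positive exactly on
$(-\frac34,\frac34)$.

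\begin{proof}[Proof of Lemma~\ref{lm:bnonzero}]
For $s\le s'$, the polynomial $G=Q_{s'}-Q_s$ is non-negative, $G(0)\le1$, and
$G(0)+G(x)-2G(x/2)=(s'-s)x^2/2$. Hence
\begin{equation}\label{eq:osc}
0\le Q_{s'}(x)-Q_s(x)\le1\quad\Longrightarrow\quad(s'-s)\,x^2\le4 .
\end{equation}

\emph{Step 1: the competitor.} Extend $W$ by $0$ for $t<0$ and by $2$ for
$t>h(x)$. It is then Lipschitz and non-decreasing in $t$, with $0\le W\le2$. Put
$\alpha_-(\sg)=\max\{2\sg-1,0\}$ and $\alpha_+(\sg)=\min\{2\sg,1\}$, and
consider the problem
\[
\ga_\sg''=W(x,\ga_\sg)\ \text{ on }[-R,R],\qquad
\ga_\sg(\pm R)=Q_{\alpha_\pm(\sg)}(\pm R).
\]
A solution exists by shooting, since $W$ is bounded. The difference of two
solutions of the equation is convex where it is positive. So solutions are
unique, are ordered like their boundary values, and depend continuously on them.
Each $Q_s$ solves the equation. Thus $\ga$ is a family with $\ga_0=0$, $\ga_1=h$
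and $Q_{\alpha_-(\sg)}\le\ga_\sg\le Q_{\alpha_+(\sg)}$. Define
\[
\zeta_\sg=\la\ga_\sg+(1-\la)Q_{\alpha_\pm(\sg)}\qquad\text{for }0\le\pm x\le R .
\]
Two curves $\ga_\sg$ meeting at an interior point are tangent there, and so they
coincide. Hence $\zeta$ is strictly increasing in $\sg$ where $\la>0$, and it is
a tame competitor.

\emph{Step 2: the positive term in \eqref{eq:id}.} We have $\tilde W=W$ for
$|x|\le R/2$. The function $d=\ga_\sg-Q_{\alpha_-(\sg)}$ is non-negative and
convex, with $d(-R)=0$ and $d(0)\le1$. Therefore
\begin{equation}\label{eq:d}
0\le\ga_\sg-Q_{\alpha_-(\sg)}\le1\ \text{ on }[-R,0],\qquad
0\le Q_{\alpha_+(\sg)}-\ga_\sg\le1\ \text{ on }[0,R],
\end{equation}
the second statement being symmetric to the first. On $[-R,-R/2]$, convexity
gives $0\le d'\le2/R$, and \eqref{eq:osc} gives $0\le d''\le32/R^2$. There,
along $\zeta_\sg$,
\[
\tilde W-W=(\la d)''-\big(W(x,Q_{\alpha_-(\sg)}+\la d)-W(x,Q_{\alpha_-(\sg)})\big),
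\]
and the term in parentheses lies between $0$ and $d''$. So
$|\tilde W-W|\le C/R^2$, and the same holds on $[R/2,R]$. Since
$|\Sigma|\le CR^3$, we get $\iint(\tilde W-W)^2\le C/R$.

\emph{Step 3: the negative term in \eqref{eq:id}.} The curve $\Gamma=\ga_{1/2}$
goes from $(-R,0)$ to $(R,h(R))$. It is not tangent to any $Q_s$, since both
solve the same second order equation. Hence it meets each $Q_s$ at a single
point $x(s)$, which is a smooth increasing function of $s$, and
\[
V(s):=\Gamma'(x(s))-Q_s'(x(s))>0 .
\]
We have $V(s)+b_s=\Gamma'(x(s))-2s\,x(s)$ and $\Gamma''(x(s))=2s$. So
\[
\frac{d}{ds}\big(V(s)+b_s\big)=-2x(s).
\]
Thus $V+b$ is concave. It is positive at $s=0$ and $s=1$, and therefore
$V\ge-b$ on $[0,1]$.

Fix $s$ such that $m:=-b_s\ge16/R$, and write $V=V(s)\ge m$. By
\eqref{eq:disc}, $m^2\le4\min\{s,1-s\}$, so $m\le2$. By \eqref{eq:d} and
\eqref{eq:osc}, we have $s\,x(s)^2\le4$ if $x(s)\le0$, and $(1-s)\,x(s)^2\le4$
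if $x(s)\ge0$. In both cases $|x(s)|\le4/m\le R/4$.

Let $|x-x(s)|\le m/64$. Then $\la(x)=1$. Since $|\Gamma''-Q_s''|\le2$,
\[
|\Gamma(x)-Q_s(x)|\le\frac{Vm}{32},\qquad\Gamma'(x)-Q_s'(x)\ge V-\frac m{32}.
\]
Choose $\sg$ with $\ga_\sg(x)=Q_s(x)$. The function $e=\Gamma-\ga_\sg$ does not
change sign, and $|e''|\le2$. Taylor's formula at $x\pm\delta$, with
$\delta=m/8$, gives
\[
|e'(x)|\le\frac{|e(x)|}{\delta}+\delta\le\frac V4+\frac m8 .
\]
Consequently
\[
v(x,Q_s(x))=\ga_\sg'(x)-Q_s'(x)\ge V-\frac m{32}-\frac V4-\frac m8\ge\frac m2 .
\]
It follows that $\int v(x,Q_s(x))^2\,dx\ge m^3/128$. The change of variables
$t=Q_s(x)$ yields
\[
\iint_\Sigma v^2W_t\,dx\,dt=2\int_0^1\!\!\int_{-R}^Rv(x,Q_s(x))^2\,dx\,ds
\ge\frac1{64}\int_0^1(b_s^-)^3\,ds-\frac C{R^3}.
\]
Together with Step 2 and \eqref{eq:id}, this proves the lemma.
\end{proof}

The case $b\equiv0$ corresponds to graphical strips, for which Young \cite{Y2}
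characterized area minimality. We deform $Q$ at small cost into the path
$\sg h$, and then use the instability of the graph $u=xt/(1+x^2)$, which goes
back to Danielli, Garofalo and Nhieu \cite{DGN}.

\begin{proof}[Proof of Lemma~\ref{lm:bzero}]
Consider first the strict path $\sg h$, for which $U=th'/h$ and $W=2t/h$. Choose
$R_0$ and $\phi\in C_c^\infty(-R_0,R_0)$ with
\[
\int\Big(\frac{(\phi')^2}{h}-\frac{2\phi^2}{h^2}\Big)dx<0 .
\]
The function $\phi(x)=\la_1(x/R_0)$ has this property for large $R_0$. Take
$0\not\equiv\psi\in C_c^\infty(0,1)$ and put $v=\delta\,\psi(t/h)\,\phi/h$. The
solutions of $\omega_\sg'=(U+v)(x,\omega_\sg)$ that equal $\sg h$ near $-R_0$
form a tame competitor on $[-R_0,R_0]$. Near $R_0$ they equal $\alpha(\sg)h$ for
some relabelling $\alpha$. Since $v_x+(Uv)_t=\delta\,\psi(t/h)\,\phi'/h$,
identity \eqref{eq:id} gives
\[
\EE(\omega)-\EE(\sg h)=\delta^2\int_0^1\psi^2\,ds
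\int\Big(\frac{(\phi')^2}{h}-\frac{2\phi^2}{h^2}\Big)dx+O(\delta^3).
\]
We fix $\delta$ so that this quantity is a negative number $-e_0$.

Now let $Q_\sg=a_\sg+\sg x^2$ and $R\ge2R_0$. Put $e=\sg-a_\sg$, so that
$|e|\le1$ and $e$ vanishes at $\sg=0,1$. The family
\[
\eta_\sg=Q_\sg+\la e=(1-\la)Q_\sg+\la\,\sg h
\]
is a competitor for $Q$, and it equals $\sg h$ on $[-R_0,R_0]$. With dots
denoting derivatives in $\sg$,
\[
\EE(\eta)-\EE(Q)=\int_{-R}^R\!\int_0^1\Big(4\sg^2\la\dot e+4\sg e\la''x^2
+4\sg e\la''(\dot a+\la\dot e)+(\la''e)^2\dot\eta\Big)\,d\sg\,dx .
\]
Since $\int\la''x^2\,dx=2\int\la\,dx$, the first two terms contribute
$4\int\la\,dx\,\big[\sg^2e\big]_0^1=0$. The functions $\dot a+\la\dot e$ and
$\dot\eta$ are non-negative, and their integrals in $\sg$ are $1$ and $h(x)$. As
$|\la''|\le C/R^2$, the last two terms contribute at most $C/R$.

Finally, let $\zeta_\sg$ equal $\eta_\sg$ on $[-R,-R_0]$, $\omega_\sg$ on
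$[-R_0,R_0]$, and $\eta_{\alpha(\sg)}$ on $[R_0,R]$. This is a competitor for
$Q$, and $\EE(\zeta)=\EE(\eta)-e_0\le\EE(Q)-e_0+C/R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} L.~Ambrosio, F.~Serra Cassano, and D.~Vittone. Intrinsic regular
hypersurfaces in Heisenberg groups. \emph{J. Geom. Anal.}, 16:187--232, 2006.

\bibitem{ADD} G.~Antonelli, D.~Di Donato, and S.~Don. Distributional solutions
of Burgers' type equations for intrinsic graphs in Carnot groups of step 2.
\emph{Potential Anal.}, 59:1481--1506, 2023.

\bibitem{BCS} F.~Bigolin, L.~Caravenna, and F.~Serra Cassano. Intrinsic
Lipschitz graphs in Heisenberg groups and continuous solutions of a balance
equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32:925--963,
2015.

\bibitem{BS1} F.~Bigolin and F.~Serra Cassano. Intrinsic regular graphs in
Heisenberg groups vs.\ weak solutions of non-linear first-order PDEs.
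\emph{Adv. Calc. Var.}, 3:69--97, 2010.

\bibitem{BS2} F.~Bigolin and F.~Serra Cassano. Distributional solutions of
Burgers' equation and intrinsic regular graphs in Heisenberg groups.
\emph{J. Math. Anal. Appl.}, 366:561--568, 2010.

\bibitem{CC} L.~A. Caffarelli and A.~C\'ordoba. An elementary regularity theory
of minimal surfaces. \emph{Differential Integral Equations}, 6:1--13, 1993.

\bibitem{CCM} L.~Capogna, G.~Citti, and M.~Manfredini. Regularity of
non-characteristic minimal graphs in the Heisenberg group $\hh^1$.
\emph{Indiana Univ. Math. J.}, 58:2115--2160, 2009.

\bibitem{CHY} J.-H. Cheng, J.-F. Hwang, and P.~Yang. Regularity of $C^1$ smooth
surfaces with prescribed $p$-mean curvature in the Heisenberg group.
\emph{Math. Ann.}, 344:1--35, 2009.

\bibitem{Da} C.~M. Dafermos. Continuous solutions for balance laws.
\emph{Ric. Mat.}, 55:79--91, 2006.

\bibitem{DGN} D.~Danielli, N.~Garofalo, and D.~M. Nhieu. A notable family of
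entire intrinsic minimal graphs in the Heisenberg group which are not perimeter
minimizing. \emph{Amer. J. Math.}, 130:317--339, 2008.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations,
transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{EG} L.~C. Evans and R.~F. Gariepy. \emph{Measure theory and fine
properties of functions}. CRC Press, revised edition, 2015.

\bibitem{FSS} B.~Franchi, R.~Serapioni, and F.~Serra Cassano. Rectifiability and
perimeter in the Heisenberg group. \emph{Math. Ann.}, 321:479--531, 2001.

\bibitem{Ga} M.~Galli. The regularity of Euclidean Lipschitz boundaries with
prescribed mean curvature in three-dimensional contact sub-Riemannian manifolds.
\emph{Nonlinear Anal.}, 136:40--50, 2016.

\bibitem{GaR} M.~Galli and M.~Ritor\'e. Regularity of $C^1$ surfaces with
prescribed mean curvature in three-dimensional contact sub-Riemannian manifolds.
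\emph{Calc. Var. Partial Differential Equations}, 54:2503--2516, 2015.

\bibitem{GR1} G.~Giovannardi and M.~Ritor\'e. Regularity of Lipschitz boundaries
with prescribed sub-Finsler mean curvature in the Heisenberg group $\hh^1$.
\emph{J. Differential Equations}, 302:474--495, 2021. Numbering as in
arXiv:2010.14882.

\bibitem{GR2} G.~Giovannardi and M.~Ritor\'e. The Bernstein problem for
$(X,Y)$-Lipschitz surfaces in three-dimensional sub-Finsler Heisenberg groups.
\emph{Commun. Contemp. Math.}, 26, 2024. arXiv:2105.02179.

\bibitem{JLS} R.~Jensen, P.-L. Lions, and P.~E. Souganidis. A uniqueness result
for viscosity solutions of second order fully nonlinear partial differential
equations. \emph{Proc. Amer. Math. Soc.}, 102:975--978, 1988.

\bibitem{KS} B.~Kirchheim and F.~Serra Cassano. Rectifiability and
parameterization of intrinsic regular surfaces in the Heisenberg group.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 3:871--896, 2004.

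\bibitem{NG} S.~Nicolussi Golo. Some remarks on contact variations in the first
Heisenberg group. \emph{Ann. Acad. Sci. Fenn. Math.}, 43:311--335, 2018.

\bibitem{NS} S.~Nicolussi Golo and F.~Serra Cassano. The Bernstein problem for
Lipschitz intrinsic graphs in the Heisenberg group. \emph{Calc. Var. Partial
Differential Equations}, 58, Paper No.~141, 2019.

\bibitem{NSV} S.~Nicolussi Golo, F.~Serra Cassano, and M.~Vedovato. The
Bernstein problem for Sobolev intrinsic graphs in the Heisenberg group.
arXiv:2508.13717, 2025.

\bibitem{Pa} S.~D. Pauls. $H$-minimal graphs of low regularity in $\hh^1$.
\emph{Comment. Math. Helv.}, 81:337--381, 2006.

\bibitem{PR} J.~Pozuelo and M.~Ritor\'e. Pansu-Wulff shapes in $\hh^1$.
arXiv:2007.04683, 2020.

\bibitem{Wa} C.~Wang. Viscosity convex functions on Carnot groups.
arXiv:math/0309079, 2003.

\bibitem{Y1} R.~Young. Harmonic intrinsic graphs in the Heisenberg group.
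arXiv:2012.09754, 2020.

\bibitem{Y2} R.~Young. Area-minimizing ruled graphs and the Bernstein problem in
the Heisenberg group. arXiv:2105.08890, 2021.

\end{thebibliography}

\end{document}
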